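\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Push}{\operatorname{Push}}
\newcommand{\Sp}{\operatorname{Sp}}
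\newcommand{\ab}{\operatorname{ab}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cyl}{\mathbf{c}}
\newcommand{\sdl}{\\[0.3cm]}

\begin{document}

\title[The Johnson filtration and the lower central series]
{On the gap between the Johnson filtration \\ and the lower central series of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compare the lower central series of the Torelli group $\mathcal I$
with the Johnson filtration $(\mathcal M[k])_k$ of the mapping class group,
over the integers and in all degrees.
We prove that, once a handle is added to the surface,
$\mathcal M[20n]$ is central in the mapping class group modulo $\Gamma_n\mathcal I$.
We also prove that the Casson invariant takes every integer value
on every term of the Johnson filtration.
In large genus, the image of $\mathcal M[20n]$ in $\mathcal I/\Gamma_n\mathcal I$
is thus the direct sum of a finite abelian group
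and a copy of $\mathbb Z$ measured by the Casson invariant.
As applications, the $J_{20n}$-equivalence of $3$-manifolds implies their $Y_n$-equivalence
up to connected sum with a homology sphere,
and the congruence kernel of the mapping class group becomes central after one stabilization.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec:intro}

Throughout, $\Sigma$ denotes an oriented surface of genus $g\geq 3$
which is compact, connected and bounded by a single circle.
We write $\pi$ for its fundamental group (based on $\partial\Sigma$),
$H$ for its first homology group,
$\calM=\calM(\Sigma)$ for its mapping class group relative to the boundary,
and $\calI=\calI(\Sigma)$ for its Torelli group.
The latter carries two natural filtrations.
One is its lower central series $(\Gamma_k\calI)_{k\geq 1}$.
The other is the \emph{Johnson filtration}
$$
\calM[k]:=\ker\big(\calM\longrightarrow \Aut(\pi/\Gamma_{k+1}\pi)\big),
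$$
which begins with $\calM[1]=\calI$ and the Johnson subgroup $\calM[2]=\calK$.
Since $\Gamma_k\calI\subset\calM[k]$, there are homomorphisms
\begin{equation} \label{eq:graded}
\Gamma_k\calI/\Gamma_{k+1}\calI\longrightarrow \calM[k]/\calM[k+1].
\end{equation}
A basic problem, recorded by Faes, Massuyeau and Sato as \cite[Problem C]{FMS24},
is to measure how far the two filtrations are from each other.

With rational coefficients, much is known.
Hain proved that \eqref{eq:graded} is rationally surjective \cite{Ha97}.
When $g$ is large compared to $k$,
Kupers and Randal-Williams showed that its rational kernel is central \cite{KRW23},
and Naef and Willwacher recently showed that it vanishes for $k\geq 3$ \cite{NW26}.
In degree $2$, the rational kernel is a line,
which is detected by Morita's core of the Casson invariant \cite{Mor89,Mor91}.
Over the integers, the kernel of \eqref{eq:graded} has been determined
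for $k=1$ by Johnson \cite{Jo85b}, and for $k=2$ in \cite{FMS24}.
The latter work shows, in particular, that
\begin{equation} \label{eq:FMS}
\Gamma_3\calI=\ker\big(\lambda:\calM[3]\longrightarrow\Z\big).
\end{equation}
Here $\lambda(f)$ is the Casson invariant of the homology $3$-sphere $S_f$
obtained by twisting the genus $g$ Heegaard splitting of $S^3$ by $f\in\calI$;
on $\calM[3]$, this is a conjugacy-invariant homomorphism \cite{Mor89}.\\

Our aim is to compare the two filtrations over the integers in all degrees.
An element of the kernel of \eqref{eq:graded} may well be detected further down the Johnson filtration.
For instance, the kernel $\calK/\Gamma_2\calI$ in degree $1$ has order $2^{2g^2+g+1}$,
but the image of $\calM[3]$ in it has order $2$.
We therefore ask what remains of $\calM[k]$ modulo $\Gamma_n\calI$ when $k$ is large compared to~$n$.
This is a nilpotent counterpart of the congruence subgroup problem.
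As for arithmetic groups, the first step is to prove that what remains is central.

Let $\Sigma^+$ be the boundary connected sum of $\Sigma$ with a one-holed torus,
and let $\calM^+$ and $\calI^+$ be its mapping class group and its Torelli group.
We regard $\calM$ as a subgroup of $\calM^+$.\sdl
\textbf{Theorem~A.}
\emph{Let $g\geq 3$ and $n\geq 1$.
Then $\big[\calM[20n],\calM^+\big]\subset\Gamma_n\calI^+$.}\sdl
No relation between $g$ and $n$ is assumed.
The proof, in Section~\ref{sec:A}, is elementary.
We show that $\calM^+$ is generated by a Dehn twist disjoint from $\Sigma$
and by the maps which push one foot of the new handle around $\Sigma$.
The commutator of $f\in\calM$ with such a map depends only on the action of $f$ on loops.
This use of ``Push'' maps comes from \cite[Prop.~2.4]{FMS24},
where one pushes a subsurface with separating boundary.
The general scheme is that of the classical proof that $K_2$ is central
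in the Steinberg group \cite[\S 5]{Mi71}.

The second step is to identify the contribution of the Casson invariant.
Morita proved that $\lambda(\calM[3])=\Z$, and asked whether $\lambda$
vanishes on some deeper term. Hain showed that it does not \cite{Ha97},
but his argument is rational and says nothing about the index of $\lambda(\calM[k])$ in $\Z$.
In particular, it leaves open whether the Rochlin invariant $\lambda \bmod 2$ vanishes on some $\calM[k]$.
Faes obtained $\lambda(\calM[4])=\Z$ by an explicit construction \cite{Fa22},
and deduced that every homology sphere has a gluing map in $\calM[4]$.
Pitsch and Riba then showed that the Poincar\'e sphere has none in $\calM[5]$ \cite{PR23}.
We settle the question for all~$k$.\sdl
\textbf{Theorem~B.}
\emph{Let $g\geq 3$ and $k\geq 3$. Then $\lambda(\calM[k])=\Z$.
More generally, $\lambda(\Lambda\cap\calM[k])=\Z$ for every finite-index subgroup $\Lambda$ of $\calM$.}\sdl
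Consequently, no term of the Johnson filtration lies in $[\calI,\calI]$,
and $\calM[3]=\calM[k]\cdot\Gamma_3\calI$ for all $k\geq 3$;
the case $k=4$ of this identity is \cite[Cor.~4.6]{FMS24}.
The proof, in Section~\ref{sec:B}, combines Morita's description of $\lambda$
in terms of the signature cocycle with Deligne's theorem
on the central extension of $\Sp_{2g}(\Z)$ \cite{De78}.
That the signature cocycle is responsible for the failure of injectivity
is the insight of Hain's proof, which has a pro-$\ell$ version due to Hain and Matsumoto \cite{HaM09}.
Deligne's theorem supplies the exact integer.

Section~\ref{sec:applications} contains three applications.
The first one answers our initial question in large genus, up to a finite central group.\sdl
\textbf{Theorem~C.}
\emph{For each $n\geq 3$, there is a $g_0$ with the following property.
If $g\geq g_0$ and $k\geq 20n$, then the image of $\calM[k]$ in $\calM/\Gamma_n\calI$ is central,
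and $\lambda$ maps it onto $\Z$ with finite kernel.}\sdl
The finiteness of the kernel is the only point where we use \cite{NW26}.

The second application concerns the $Y$-filtration of Goussarov and Habiro
on the monoid of homology cylinders, whose comparison with the Torelli group is \cite[Problem D]{FMS24}.
Let $\cyl(f)$ denote the mapping cylinder of $f\in\calI$.
If $\cyl(f)$ is $Y_n$-equivalent to the trivial cylinder, then $f\in\calM[n]$.
The converse direction was studied for $n\leq 3$ by Massuyeau and Meilhan \cite{MM13}.
In general, the only obstruction to a converse is a homology sphere, up to a linear change of index.\sdl
\textbf{Theorem~D.}
\emph{Let $g\geq 3$ and $n\geq 1$. For every $f\in\calM[20n]$, the homology cylinder $\cyl(f)$
is $Y_n$-equivalent to the connected sum $(\Sigma\times[-1,1])\,\sharp\, S_f$.}\sdl
The third application is about finite quotients.
A \emph{congruence subgroup} of $\calM$ is a subgroup containing the kernel of
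$\calM\to\Aut(\pi/\pi_0)$ for some characteristic finite-index subgroup $\pi_0$ of $\pi$.
The congruence subgroup problem asks whether all finite-index subgroups are of this kind \cite{Iv06}.
The argument for Theorem~A gives the following.\sdl
\textbf{Theorem~E.}
\emph{Let $g\geq 3$. For every homomorphism from $\calM^+$ onto a finite group~$Q$,
some congruence subgroup of $\calM$ is mapped to the center of $Q$.}\sdl
In other words, the congruence kernel of $\calM$ has central image
in the profinite completion of~$\calM^+$.

Several questions are left open.
We do not know whether the finite kernel in Theorem~C is always trivial, as it is for $n=3$ by \eqref{eq:FMS}.
Nor do we know whether the added handle can be dispensed with in Theorems~A and~E
for a fixed genus. We do not compute the individual kernels of \eqref{eq:graded},
and we have not tried to optimize the constant $20$.\\

\noindent
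\textbf{Conventions.}
Commutators are $[x,y]=xyx^{-1}y^{-1}$.
For a normal subgroup $N$ of a group $G$, we put
$[N,{}_0G]:=N$ and $[N,{}_{m+1}G]:=\big[[N,{}_mG],G\big]$.
Mapping classes of a subsurface are extended by the identity.
This preserves both filtrations, and it does not change $S_f$.
The Dehn twist along $c$ is $T_c$, the intersection form of $H$ is $\omega$,
and $\Z_m:=\Z/m\Z$. \hfill $\blacksquare$

\section{Proof of Theorem~A} \label{sec:A}

We first give a criterion for an element of $\calM$ to be central in an arbitrary quotient of~$\calM^+$.
We then check it for the quotient $\calM^+/\Gamma_n\calI^+$.

\subsection{Pushing a foot of the new handle} \label{subsec:push}

We pass from $\Sigma$ to $\Sigma^+$ in two steps.
Let $W$ be the boundary connected sum of $\Sigma$ with an annulus,
and let $\delta$ be the boundary circle of the annulus which is not involved in the sum.
Then $\Sigma^+$ is obtained from $W$ by attaching a band which joins the two boundary circles of the annulus.
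Let $b\subset\Sigma^+$ be a simple closed curve which runs once along this band and once across the annulus.
Thus $b$ is disjoint from $\Sigma$, and $b\cap W$ is an arc with exactly one endpoint on $\delta$.

Let $\overline W$ be the result of capping off $\delta$ with a disk.
It is the boundary connected sum of $\Sigma$ with a disk, so that $\calM\to\calM(\overline W)$ is an isomorphism.
Let $\widetilde\pi$ be the fundamental group of the unit tangent bundle of $\overline W$,
based at a vector in the capping disk.
We have Birman's exact sequence \cite[\S 4.2.5]{FM12}
\begin{equation} \label{eq:Birman}
\widetilde\pi \stackrel{\Push}{\longrightarrow}\calM(W)\longrightarrow\calM(\overline W)\longrightarrow 1,
\end{equation}
where $\Push$ is an anti-homomorphism. From now on we compose it with $\calM(W)\to\calM^+$, and we set
$$
P:=\Push(\widetilde\pi)\subset\calM^+.
$$
The group $\calM$ acts on $\widetilde\pi$, and $f\Push(u)f^{-1}=\Push(f_*u)$. Hence
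\begin{equation} \label{eq:commutator}
[f,\Push(u)]=\Push\big(u^{-1}f_*(u)\big)\qquad \hbox{for all } f\in\calM,\ u\in\widetilde\pi.
\end{equation}
A non-singular vector field on $\overline W$ identifies $\widetilde\pi$ with $\pi\times\Z$. In these terms,
\begin{equation} \label{eq:action}
f_*(x,r)=\big(f_*(x),\,r+w_f(x)\big),
\end{equation}
where $w_f\in\Hom(\pi,\Z)$ records the change of winding numbers.
By \cite{Jo80}, we have $w_f=0$ for $f\in\calK$.

\begin{lemma} \label{lem:generation}
The group $\calM^+$ is generated by $P$ and $T_b$.
\end{lemma}

\begin{proof}
Let $Z$ be the subgroup generated by $P$ and $T_b$,
and let $c$ be any simple closed curve in the interior of $\Sigma$.
Join $c$ to $\delta$ by an arc in $W\setminus b$ whose interior misses $c$.
A regular neighborhood in $W$ of the union of $c$, $\delta$ and this arc is a pair of pants.
Two of its boundary curves are isotopic to $c$ and $\delta$; call the third one $c'$.
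The curves $c$ and $c'$ are isotopic in $\overline W$, so that
$$
p:=T_{c'}T_c^{-1}
$$
belongs to $P$ by \eqref{eq:Birman}.
The curve $b$ is disjoint from $c$ and meets $c'$ exactly once.
Hence $T_b$ commutes with $T_c$, and it satisfies the braid relation with $T_{c'}$. This gives
$$
p\,T_b\,p^{-1}=T_{c'}T_bT_{c'}^{-1}=T_b^{-1}T_{c'}T_b.
$$
It follows that $T_{c'}\in Z$, and then that $T_c\in Z$.
As $\calM$ is generated by Dehn twists, we obtain $\calM\subset Z$.
By \eqref{eq:Birman}, the image of $\calM(W)$ is contained in $Z$.

It remains to see that $\calM(W)$ and $T_b$ generate $\calM^+$.
This group is generated by the twists along Humphries' curves \cite[\S 4.4]{FM12},
namely a chain $c_1,\dots,c_{2g+2}$ filling $\Sigma^+$
and a boundary curve $c_0$ of a neighborhood of $c_1\cup c_2\cup c_3$.
There is a proper arc which meets $c_{2g+2}$ once and misses all the other $c_i$.
Any two pairs consisting of a proper arc and a simple closed curve which meet once
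are related by a homeomorphism of $\Sigma^+$.
So we may assume that $c_{2g+2}=b$ and that the arc is the co-core of the band.
Then $c_0,\dots,c_{2g+1}$ lie in $W$, and we are done.
\end{proof}

\begin{proposition} \label{prop:criterion}
Let $\varphi:\calM^+\to Q$ be a surjective homomorphism and let $f\in\calM$.
If $\varphi\circ\Push$ is trivial on $u^{-1}f_*(u)$ for all $u\in\widetilde\pi$,
then $\varphi(f)$ is central in $Q$.
\end{proposition}

\begin{proof}
The element $\varphi(f)$ commutes with $\varphi(P)$ by \eqref{eq:commutator}.
It commutes with $\varphi(T_b)$ because $b$ is disjoint from $\Sigma$.
Now apply Lemma~\ref{lem:generation}.
\end{proof}

\subsection{The lower central series of $P$}

Since $\delta$ does not separate $\Sigma^+$, the group $P$ is not contained in $\calI^+$.
However, it acts unipotently on $\calI^+_{\ab}$, and this will be enough.
The next lemma is a form of Hall's nilpotency criterion \cite{Hal58},
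for which linear bounds go back to Stewart \cite{St66}.

\begin{lemma} \label{lem:Hall}
Let $N$ be a normal subgroup of a group $G$, and assume that $[N,{}_sG]\subset[N,N]$ for some $s\geq 1$.
Then $[N,{}_mG]\subset\Gamma_nN$ whenever $m>s(2n-3)$.
\end{lemma}

\begin{proof}
Set $N_m:=[N,{}_mG]$ and $\nu(m):=\lceil (m+s)/2s\rceil$.
The inequality $m>s(2n-3)$ means that $\nu(m)\geq n$,
so it suffices to prove $N_m\subset\Gamma_{\nu(m)}N$.
We argue by induction on $m$. For $m\leq s$ we have $\nu(m)=1$, and there is nothing to prove.

Let $m>s$. For normal subgroups $A,B$ of $G$, the three subgroups lemma gives
$[[A,B],G]\subset[[A,G],B]\cdot[A,[B,G]]$, and we also have $[AB,G]=[A,G]\cdot[B,G]$.
Applying this $m-s$ times to the inclusion $N_s\subset[N_0,N_0]$, we get
$$
N_m\subset\prod_{i+j=m-s}[N_i,N_j].
$$
By induction, each factor lies in $\Gamma_{\nu(i)+\nu(j)}N$.
Finally $\nu(i)+\nu(j)\geq\nu(m)$, since $(i+s)+(j+s)=m+s$.
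\end{proof}

\begin{lemma} \label{lem:P}
For every $n\geq 1$, we have $\Gamma_{20n}P\subset\Gamma_n\calI^+$.
\end{lemma}

\begin{proof}
Let $H^+:=H_1(\Sigma^+;\Z)$ and let $a\in H^+$ be the class of $\delta$.
The image of $H_1(W;\Z)$ is $a^\perp=H\oplus\Z a$.
The group $P$ fixes $a$, so it acts trivially on $H^+/a^\perp$.
It also acts trivially on $a^\perp/\Z a=H_1(\overline W;\Z)$, by \eqref{eq:Birman}.
Hence it acts trivially on the three successive quotients of the flag
$0\subset\Z a\subset a^\perp\subset H^+$, and $\Gamma_3P\subset\calI^+$.

Choose a basis of $H^+$ made of $a$, a basis of $H$ and the class of $b$,
and give these vectors the weights $1$, $0$ and $-1$ respectively.
In each exterior power $\Lambda^jH^+$, the basis monomials have weight $-1$, $0$ or $1$,
because $a$ and $b$ occur at most once in them.
For $p\in P$, the operator $p-1$ sends a monomial to a combination of monomials of strictly larger weight.
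So the cube of the augmentation ideal of $\Z[P]$ annihilates $\Lambda^jH^+$.

By Johnson's theorem \cite{Jo85b}, the $\Sp(H^+)$-module $\calI^+_{\ab}$ has a filtration with successive quotients
$$
\Lambda^3H^+,\qquad \Lambda^2H^+\otimes\Z_2,\qquad H^+\otimes\Z_2,\qquad \Z_2.
$$
It is therefore annihilated by the power $3+3+3+1=10$ of the augmentation ideal.
In other words, the group $G:=P\cdot\calI^+$ satisfies $[\calI^+,{}_{10}G]\subset[\calI^+,\calI^+]$.
Since $20n-3>10(2n-3)$, Lemma~\ref{lem:Hall} gives
$$
\Gamma_{20n}P=[\Gamma_3P,{}_{20n-3}P]\subset[\calI^+,{}_{20n-3}G]\subset\Gamma_n\calI^+. \qedhere
$$
\end{proof}

We can now prove Theorem~A. Let $f\in\calM[20n]$. Then $w_f=0$, so \eqref{eq:action} shows that
$u^{-1}f_*(u)$ belongs to $\Gamma_{20n}\pi\times\{0\}=\Gamma_{20n}\widetilde\pi$ for all $u\in\widetilde\pi$.
By Lemma~\ref{lem:P}, $\Push$ maps this element to $\Gamma_n\calI^+$.
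By Proposition~\ref{prop:criterion}, the class of $f$ is central in $\calM^+/\Gamma_n\calI^+$.

\section{Proof of Theorem~B} \label{sec:B}

We first show that no finite-index subgroup of $\calM$ constrains the Casson invariant.
We then show that any constraint imposed by $\calM[k]$ would already be imposed by a finite-index subgroup.

\subsection{Morita's function and Deligne's theorem}

Let $\tau:\Sp(H)\times\Sp(H)\to\Z$ be Meyer's signature cocycle \cite{Me73}.
We need the following results of Morita \cite[\S 5--6]{Mor89}, \cite{Mor91}.
There are a crossed homomorphism $\kappa:\calM\to H$ and a function $d:\calM\to\Z$ such that
\begin{equation} \label{eq:Morita}
d(fh)=d(f)+d(h)\pm\omega\big(\kappa(f),f_*\kappa(h)\big)\pm 3\,\tau(f_*,h_*)
\end{equation}
for all $f,h\in\calM$. Here and below, the signs are fixed by conventions and play no role.
Moreover:
\begin{itemize}
\item[(M1)] on $\calI$, the map $\kappa$ is the Chillingworth class up to sign;
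it vanishes on $\calK$, and $\kappa(\calI)=2H$;
\item[(M2)] $d(T_c)=4h(h-1)$ if $c$ bounds a subsurface of genus $h$;
\item[(M3)] $d=\pm 24\,\lambda$ on $\calM[3]$.
\end{itemize}
By \eqref{eq:Morita}, the restriction of $d$ to the subgroup
$$
\calC:=\{f\in\calI : \kappa(f)=0\}\supset\calK
$$
is a homomorphism.

Let $\widetilde{\Sp}(H)$ be the preimage of $\Sp(H)$ in the universal cover of the Lie group $\Sp(H\otimes\R)$.
It is a central extension of $\Sp(H)$ by an infinite cyclic group $\langle z\rangle$.
If $e\in H^2(\Sp(H);\Z)$ is the class of this extension, then $[\tau]=\pm 4e$ \cite{Me73,Tu84}.

\begin{theorem}[Deligne \cite{De78}] \label{th:Deligne}
Every finite-index subgroup of $\widetilde{\Sp}(H)$ contains $z^2$.
\end{theorem}

\begin{proposition} \label{prop:24}
Every finite-index subgroup $\Lambda$ of $\calM$ contains an element $f\in\calC$ with $d(f)=24$.
\end{proposition}

\begin{proof}
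Let $\calE$ be the set $\Sp(H)\times H\times\Z$ with the product
$$
(A,x,r)\cdot(B,y,s):=\big(AB,\ x+Ay,\ r+s\pm\omega(x,Ay)\pm3\,\tau(A,B)\big),
$$
the signs being those of \eqref{eq:Morita}.
Both correction terms are $2$-cocycles on $H\rtimes\Sp(H)$, so $\calE$ is a group. By \eqref{eq:Morita}, the map
$$
\Phi:\calM\longrightarrow\calE,\qquad f\longmapsto\big(f_*,\kappa(f),d(f)\big)
$$
is a homomorphism. Its image has finite index:
indeed, $\calM$ surjects onto $\Sp(H)$, we have $\kappa(\calI)=2H$, and $d(\calK)\neq 0$ by (M2).
So $\Phi(\Lambda)$ has finite index in $\calE$ too.

The triples $(A,0,r)$ form a subgroup of $\calE$.
It is a central extension of $\Sp(H)$ by $\Z$ with class $\pm3[\tau]=\pm12e$.
Hence there is a homomorphism $\Psi:\widetilde{\Sp}(H)\to\calE$ such that $\Psi(z)=(1,0,\pm12)$.
The subgroup $\Psi^{-1}(\Phi(\Lambda))$ has finite index, so it contains $z^2$ by Theorem~\ref{th:Deligne}.
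Therefore $(1,0,24)\in\Phi(\Lambda)$, which is the assertion.
\end{proof}

\subsection{From finite-index subgroups to the Johnson filtration} \label{subsec:unipotent}

We use the congruence subgroup property of unipotent groups, in the following well-known form.

\begin{lemma} \label{lem:unipotent}
Let $U$ be a group of upper unitriangular matrices in $\GL_r(\Z)$, and let $U_0$ be a finite-index subgroup of $U$.
There is an $\ell\geq 1$ such that $U_0$ contains every element of $U$ congruent to the identity modulo $\ell$.
\end{lemma}

\begin{proof}
The group $V$ of all upper unitriangular matrices is finitely generated and nilpotent.
So each of its subgroups is an intersection of finite-index subgroups \cite[Ch.~1]{Se83}.
As $U_0$ has finitely many cosets in $U$, there is a finite-index subgroup $V_0$ of $V$ with $V_0\cap U=U_0$.
For some $\ell\geq 1$, the group $V_0$ contains the $\ell$-th powers of all elementary matrices of $V$.
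By row reduction, these generate the group of all matrices of $V$ congruent to the identity modulo~$\ell$.
\end{proof}

Let $J$ be the augmentation ideal of $\Z[\pi]$.
The action of $\calM$ on the free abelian group $\Z[\pi]/J^{k+1}$ gives a representation
$$
\rho_k:\calM\longrightarrow\GL_r(\Z).
$$
Its kernel is $\calM[k]$, by Magnus' identity $\pi\cap(1+J^{k+1})=\Gamma_{k+1}\pi$.
The group $\calI$ acts trivially on each $J^i/J^{i+1}\simeq H^{\otimes i}$,
so $\rho_k(\calI)$ is upper unitriangular in a suitable basis.
We denote by $\calM(k,\ell)$ the kernel of the reduction of $\rho_k$ modulo $\ell$. It has finite index in $\calM$.

We now prove Theorem~B. Let $k\geq 3$, let $\Lambda$ be of finite index in $\calM$,
and set $D:=d(\Lambda\cap\calM[k])$. By (M3), it is enough to show that $24\in D$.

Assume that it is not so. Then $D$ lies in a finite-index subgroup $D'$ of $\Z$ which does not contain $24$:
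take $D':=D$ if $D\neq 0$, and $D':=48\Z$ otherwise. Set
$$
X:=\Lambda\cap\calC,\qquad X_0:=\{f\in X : d(f)\in D'\}.
$$
The subgroup $X_0$ has finite index in $X$, and it contains the kernel $\Lambda\cap\calM[k]$ of $\rho_k|_X$.
Applying Lemma~\ref{lem:unipotent} to $\rho_k(X_0)\subset\rho_k(X)$, we find an $\ell$ such that
$$
X\cap\calM(k,\ell)\subset X_0.
$$
But Proposition~\ref{prop:24}, applied to $\Lambda\cap\calM(k,\ell)$,
gives an element of the left-hand side on which $d$ equals $24$.
This contradiction proves Theorem~B.

\section{Comparison with other filtrations and topologies} \label{sec:applications}

In this section we prove Theorems C, D and E, and record a few other consequences.

\subsection{The image of the Johnson filtration in $\calI/\Gamma_n\calI$}

The first two corollaries hold for every $g\geq 3$.

\begin{corollary} \label{cor:three}
Let $k\geq 3$.
\begin{enumerate}
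\item We have $\calM[3]=\calM[k]\cdot\Gamma_3\calI$.
\item The Rochlin invariant is non-trivial on $\calM[k]$, and $\calM[k]\not\subset[\calI,\calI]$.
\item The intersection of the finite-index subgroups of $\calM/\Gamma_3\calI$ is $\calM[3]/\Gamma_3\calI\simeq\Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertion (1) follows from Theorem~B and \eqref{eq:FMS}, which is part of \cite[Th.~4.2]{FMS24}.
For (2), recall that $\lambda \bmod 2$ is a Birman--Craggs homomorphism on $\calI$, so it vanishes on $[\calI,\calI]$.
For (3), each finite-index subgroup contains $\calM[3]/\Gamma_3\calI$ by Theorem~B and \eqref{eq:FMS},
and the quotient $\calM/\calM[3]\subset\GL_r(\Z)$ is residually finite.
\end{proof}

The next statement extends the centrality theorem of \cite{KRW23} beyond the stable range,
at the cost of one stabilization.
Write $\Gr_j\calI:=\Gamma_j\calI/\Gamma_{j+1}\calI$ and $\Gr\calI:=\bigoplus_j\Gr_j\calI$.

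\begin{corollary} \label{cor:rational}
Let $j\geq 1$ and let $x\in\Gr_j\calI\otimes\Q$ be in the kernel of the rationalization of~\eqref{eq:graded}.
The image of $x$ in the Lie algebra $\Gr\calI^+\otimes\Q$ is central and $\Sp(H^+)$-invariant.
\end{corollary}

\begin{proof}
A non-zero multiple of $x$ is represented by some $f\in\Gamma_j\calI\cap\calM[j+1]$.
If $f\in\calM[k]$ with $k>j$, then a non-zero power of $f$ is congruent modulo $\calM[k+1]$
to an element of $\Gamma_k\calI\subset\Gamma_{j+1}\calI$, because \eqref{eq:graded} is rationally surjective \cite{Ha97}.
Repeating this, we represent a non-zero multiple of $x$ by an element of $\Gamma_j\calI\cap\calM[20(j+2)]$.
By Theorem~A, this element commutes with $\calM^+$ modulo $\Gamma_{j+2}\calI^+$.
So its class in $\Gr_j\calI^+$ is $\Sp(H^+)$-invariant and commutes with $\Gr_1\calI^+$, which generates $\Gr\calI^+$.
\end{proof}

To remove the stabilization in large genus, we use FI-modules, as Church and Putman did in \cite{CP15}.

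\begin{lemma} \label{lem:FI}
For each $n\geq 1$, we have $\calI\cap\Gamma_n\calI^+=\Gamma_n\calI$ if $g$ is large enough.
\end{lemma}

\begin{proof}
It is enough to show, for each $j<n$, that $\Gr_j\calI\to\Gr_j\calI^+$ is injective for $g$ large.
Let $V^j_g$ be the group $\Gr_j\calI$ in genus $g$ if $g\geq 3$, and $0$ otherwise.
The symmetric group $\mathfrak S_g\subset\Sp(H)$ which permutes the handles acts on it,
and the stabilization maps are equivariant.
A permutation of the last $m$ handles in genus $g+m$ is realized by a mapping class supported outside $\Sigma$,
so it fixes the image of $V^j_g$. Hence $V^j$ is an FI-module over $\Z$.

By Johnson's description of $\calI_{\ab}$ \cite{Jo85b}, the FI-module $V^1$ is generated in degree $3$,
so it is finitely generated.
The FI-module $V^j$ is a quotient of $(V^1)^{\otimes j}$, so it is finitely generated too \cite{CEF15}.
By the Noetherian property \cite{CEFN14}, the same is true of its submodule of elements which die under iterated stabilization.
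This submodule therefore vanishes in large degrees.
\end{proof}

\begin{proof}[Proof of Theorem~C]
We use the following result of Naef and Willwacher \cite[Cor.~7]{NW26}:
for $3\leq j\leq g/3$, the map \eqref{eq:graded} is rationally injective in degree $j$.
Choose $g_0\geq 3n$ such that Lemma~\ref{lem:FI} applies for all $g\geq g_0$.
Let $g\geq g_0$ and $k\geq 20n$, and let $Z$ be the image of $\calM[k]$ in $\calM/\Gamma_n\calI$.

By Theorem~A, we have $[\calM[k],\calM]\subset\calI\cap\Gamma_n\calI^+=\Gamma_n\calI$, so $Z$ is central.
It is finitely generated, being a subgroup of the finitely generated nilpotent group $\calI/\Gamma_n\calI$.
As $n\geq 3$, the map $\lambda$ induces a homomorphism $Z\to\Z$, which is onto by Theorem~B.

It remains to show that the kernel of this homomorphism is a torsion group.
Let $f\in\calM[k]$ with $\lambda(f)=0$. By \eqref{eq:FMS}, we have $f\in\Gamma_3\calI$.
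Suppose that a non-zero power of $f$ lies in $\Gamma_j\calI$, with $3\leq j<n$.
This power lies in $\calM[j+1]$, so its class in $\Gr_j\calI$ is in the kernel of \eqref{eq:graded}, and hence has finite order.
Thus a non-zero power of $f$ lies in $\Gamma_{j+1}\calI$.
By induction on $j$, a non-zero power of $f$ lies in $\Gamma_n\calI$.
\end{proof}

\subsection{Homology cylinders}

We refer to \cite{Hab00,HM12} for homology cylinders and the $Y_n$-equivalence. We need two facts.
The $Y_n$-equivalence is generated by surgeries in the interior of $3$-manifolds,
so it is preserved by gluing a fixed $3$-manifold along the boundary.
And two elements of a Torelli group which are congruent modulo the $n$-th term of its lower central series
have $Y_n$-equivalent mapping cylinders.

\begin{proof}[Proof of Theorem~D]
Let $f\in\calM[20n]$, and consider the surface $\Sigma\natural\Sigma$ of genus $2g$.
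It is obtained by adding one handle to a subsurface of genus $2g-1$ which contains the first copy of~$\Sigma$.
Theorem~A, applied to this subsurface, shows that $f\natural\id$ is central in
$\calM(\Sigma\natural\Sigma)/\Gamma_n\calI(\Sigma\natural\Sigma)$.
Now $f\natural\id$ is conjugate to $\id\natural f$, by the half-twist which exchanges the two copies of $\Sigma$.
So these two mapping classes are congruent modulo $\Gamma_n\calI(\Sigma\natural\Sigma)$, and
\begin{equation} \label{eq:swap}
\cyl(f)\,\natural\,\cyl(\id)\ \hbox{ is $Y_n$-equivalent to }\ \cyl(\id)\,\natural\,\cyl(f).
\end{equation}

Take the two systems of $g$ curves on the second copy of $\Sigma$ which form the Heegaard diagram of~$S^3$.
Given a homology cylinder over $\Sigma\natural\Sigma$,
attach $2$-handles along the first system on its bottom boundary,
and along the second system on its top boundary.
The result is a homology cylinder over $\Sigma$, and this operation preserves the $Y_n$-equivalence.
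For any $h,h'\in\calI$, it turns $\cyl(h')$ into $S_{h'}$ minus a ball,
so it transforms $\cyl(h)\natural\cyl(h')$ into $\cyl(h)\,\sharp\,S_{h'}$.
Applying it to \eqref{eq:swap}, we find that $\cyl(f)$ is $Y_n$-equivalent to $\cyl(\id)\,\sharp\,S_f$.
\end{proof}

Following \cite{MM13}, two compact connected oriented $3$-manifolds are \emph{$J_k$-equivalent}
if they are related by a sequence of twists along embedded surfaces with one boundary component,
each twist belonging to the $k$-th term of the Johnson filtration.
The $Y_k$-equivalence implies the $J_k$-equivalence. In the other direction, we have the following.

\begin{corollary}
If $M'$ is $J_{20n}$-equivalent to $M$, then $M'$ is $Y_n$-equivalent to $M\,\sharp\,S$ for some homology $3$-sphere $S$.
On the other hand, for all $k\geq 1$ and $m\in\Z$, some homology $3$-sphere with Casson invariant $m$ is $J_k$-equivalent to $S^3$.
\end{corollary}

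\begin{proof}
By adding trivial handles, we can assume that the surfaces have genus at least~$3$.
A twist by $f$ replaces a neighborhood $\Sigma\times[-1,1]$ of the surface by $\cyl(f)$,
so the first assertion follows from Theorem~D. The second one follows from Theorem~B.
\end{proof}

\subsection{Finite quotients}

The proof of Theorem~E needs one more standard lemma, which takes care of the winding numbers in \eqref{eq:action}.

\begin{lemma} \label{lem:congruence}
Every finite-index subgroup $\Lambda$ of $\calM$ which contains $\calK$ is a congruence subgroup.
\end{lemma}

\begin{proof}
We use the notation of \S\ref{subsec:unipotent} with $k=2$.
Each $\calM(2,\ell)$ is a congruence subgroup,
since it contains the subgroup acting trivially on the image of $\pi$ in the finite ring $\Z_\ell[\pi]/J^3$.
As $\Lambda$ contains $\calK=\ker\rho_2$, Lemma~\ref{lem:unipotent} gives an $\ell$ such that $\calI\cap\calM(2,\ell)\subset\Lambda$.
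The image of $\Lambda\cap\calM(2,\ell)$ in $\Sp(H)$ has finite index.
By \cite{BMS67}, it contains the principal congruence subgroup of some level $\ell'$, which we can take to be a multiple of $\ell$.
For any $f\in\calM(2,\ell')$, there is then an $h\in\Lambda\cap\calM(2,\ell)$ with the same action on $H$.
Thus $fh^{-1}\in\calI\cap\calM(2,\ell)\subset\Lambda$, and we conclude that $\calM(2,\ell')\subset\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~E]
Let $\varphi:\calM^+\to Q$ be the given homomorphism.
The kernel of $\varphi\circ\Push$ has finite index in $\widetilde\pi=\pi\times\Z$.
So it contains $\pi_0\times m\Z$, for some characteristic finite-index subgroup $\pi_0$ of $\pi$ and some $m\geq 1$.

Let $\Lambda_1$ be the kernel of $\calM\to\Aut(\pi/\pi_0)$, and let $\Lambda_2$ consist of the $f\in\calM$ such that $w_f\equiv 0 \bmod m$.
The latter is the stabilizer of the projection $\pi\times\Z\to\Z_m$ in the finite set $\Hom(\widetilde\pi,\Z_m)$, and it contains $\calK$.
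By Lemma~\ref{lem:congruence}, it is a congruence subgroup. So is $\Lambda_1\cap\Lambda_2$.
For $f\in\Lambda_1\cap\Lambda_2$, formula \eqref{eq:action} shows that $u^{-1}f_*(u)\in\pi_0\times m\Z$ for all $u\in\widetilde\pi$.
By Proposition~\ref{prop:criterion}, $\varphi(f)$ is central in $Q$.
\end{proof}

\end{document}
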